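\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\jx}{\langle x\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Absence of embedded standing waves]{A Rellich-type theorem and the absence of embedded standing waves for nonlinear Schr\"odinger systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions $u=(u_1,\ldots,u_K)$ to the system
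\[
-\Delta u=\nabla G(u)
\]
which are defined in an exterior domain of $\R^N$, $N\ge2$, and tend to $0$ at infinity. We assume that $G$ is positive definite at the origin and satisfies a one-sided Dini condition there. We prove that the integral of $G(u)$ up to radius $R$ grows faster than $R^{1-\eps}$ for every $\eps>0$, unless $u$ vanishes near infinity. If $u\in L^q$ for some finite $q$, we obtain the optimal rate $R$ of Rellich's theorem. No symmetry, sign or pointwise decay rate is assumed. Consequently, the Berestycki--Lions condition $g'(0)\le0$ is necessary also for nonradial solutions to $-\Delta u=g(u)$, and the Sobolev critical Schr\"odinger equation with a defocusing subcritical power has no standing waves. For systems with a focusing subcritical nonlinearity we show that no Lagrange multiplier is negative, even if other multipliers vanish.
\end{abstract}

\maketitle

\section{Introduction}

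Standing waves $\Phi(t,x)=e^{\mathrm{i}\lambda t}u(x)$ of the nonlinear Schr\"odinger equation
\[
\mathrm{i}\frac{\partial\Phi}{\partial t}+\Delta\Phi+f(\Phi)=0
\]
with a gauge invariant nonlinearity $f(s)=o(|s|)$ correspond to solutions of
\[
-\Delta u+\lambda u=f(u)\quad\text{in }\R^N,\qquad u\in H^1(\R^N).
\]
When the mass $\int_{\R^N}|u|^2\,dx$ is prescribed, $\lambda$ is a Lagrange multiplier and its sign is not known in advance. If $\lambda<0$, then $-\lambda$ lies inside the continuous spectrum of $-\Delta$ and the standing wave is called \emph{embedded}. One expects that there are no such waves. To treat real equations, complex equations and systems together, we write the problem as
\begin{equation}\label{eq}
-\Delta u=g(u),\qquad g=\nabla G,\quad G\in\cC^1(\R^K),\quad G(0)=0,
\end{equation}
where $u$ takes values in $\R^K$. Throughout the paper $N\ge2$. For $K=1$ the embedded case is $g'(0)>0$.

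For the linear equation $-\Delta u=u$ the question was settled by Rellich \cite{Rellich}. In an exterior domain, the integral of $|u|^2$ up to radius $R$ is at least $cR$ for every nontrivial solution. Hence no such solution lies in $L^q$ with $q\le\frac{2N}{N-1}$, see \cite{BanerjeeGarofalo}. For the nonlinear equation, Berestycki and Lions \cite[Section 2.2]{BerLions} observed that $g'(0)>0$ excludes \emph{radial} solutions in $H^1(\R^N)$. Radial solutions were later described precisely by Ev\'equoz and Weth \cite{EvequozWeth} and by Mandel, Montefusco and Pellacci \cite{MMP}: they oscillate and decay exactly like $|x|^{(1-N)/2}$.

Without symmetry, the usual argument regards $u$ as an eigenfunction of $-\Delta-W$ with $W=f(u)/u$. Positive eigenvalues are excluded by Kato's theorem \cite{Kato} if $W=o(|x|^{-1})$, and by the theorem of Koch and Tataru \cite{KochTataru} if $W\in L^{(N+1)/2}(\R^N)$. For $f(u)=\pm|u|^{p-2}u$ and $u\in H^1(\R^N)$ this gives the expected answer when
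\begin{equation}\label{eq:KTrange}
p\ge2+\frac4{N+1}.
\end{equation}
Integrability of $W$ alone cannot give more, because Ionescu and Jerison \cite{IonescuJerison} found potentials which have a positive eigenvalue and belong to $L^q(\R^N)$ for all $q>\frac{N+1}2$. So this argument says nothing about lower powers or less regular nonlinearities. Nor does it extend Rellich's estimate to solutions whose rate of decay is unknown.

Our aim is to close this gap by using the fact that \eqref{eq} is autonomous and variational. We assume that for some $c_0,\delta>0$ and all $|s|\le\delta$
\begin{itemize}
\item[(G1)] $G(s)\ge c_0|s|^2$,
\item[(G2)] $s\cdot g(s)\le\big(2+\omega(|s|)\big)G(s)$, where $\omega$ is a Dini function.
\end{itemize}
By a \emph{Dini function} we mean a nondecreasing function $\omega$ on $[0,\delta]$, positive on $(0,\delta]$, with $\omega(0)=0$ and $\int_0^\delta\omega(\tau)\tau^{-1}\,d\tau<\infty$. For $\rho>0$ let
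\[
\Om_\rho:=\{x\in\R^N:|x|>\rho\},\qquad A_R:=\{x\in\R^N:2\rho<|x|<R\}.
\]
Our main result is a nonlinear version of Rellich's theorem.

\begin{Th}\label{th:Rellich}
Assume \emph{(G1)} and \emph{(G2)}. Let $u:\Om_\rho\to\R^K$ be a continuous distributional solution to \eqref{eq} such that $u(x)\to0$ as $|x|\to\infty$. Then either $u=0$ outside some ball, or the following hold.
\begin{itemize}
\item[(i)] For every $\eps>0$, $\displaystyle\lim_{R\to\infty}\frac1{R^{1-\eps}}\int_{A_R}G(u)\,dx=\infty$.
\item[(ii)] If $|u|\in L^q(\Om_{2\rho})$ for some $q\in[1,\infty)$, then $\displaystyle\liminf_{R\to\infty}\frac1R\int_{A_R}G(u)\,dx>0$.
\end{itemize}
\end{Th}

The rate in (ii) is attained by the radial solutions mentioned above. The assumptions hold in the standard situation, as we now check.

\begin{Prop}\label{prop:G}
Suppose that $g(s)=Bs+O(|s|\omega_0(|s|))$ as $s\to0$, where $B$ is a positive definite matrix and $\omega_0$ is a Dini function. Then \emph{(G1)} and \emph{(G2)} hold.
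\end{Prop}

\begin{proof}
We have $G(s)=\int_0^1s\cdot g(\tau s)\,d\tau=\frac12Bs\cdot s+O(|s|^2\omega_0(|s|))$. Since $\omega_0(\tau)\to0$ as $\tau\to0$, this gives (G1). Moreover, $s\cdot g(s)-2G(s)=O(|s|^2\omega_0(|s|))$, so (G2) holds with $\omega=C\omega_0$.
\end{proof}

Theorem \ref{th:Rellich} also applies to nonlinearities which are not Lipschitz continuous at $0$, for instance $|s|^{p-2}s$ with $1<p<2$ or $-s\log|s|$. For these, $s\cdot g(s)\le2G(s)$.

For solutions in the whole space we obtain the absence of embedded standing waves.

\begin{Th}\label{th:H1}
Assume \emph{(G1)}, \emph{(G2)} and
\begin{equation}\label{eq:growth}
|g(s)|\le C(|s|+|s|^{\bar p-1})\quad\text{for }s\in\R^K,
\end{equation}
where $\bar p=2^*$ if $N\ge3$, and $\bar p\in(2,\infty)$ is arbitrary if $N=2$. Then $u=0$ is the only solution to \eqref{eq} in $H^1(\R^N)^K$.
\end{Th}

We give three consequences. The first turns the existence theorem of \cite{BerLions} into an equivalence, for radial and nonradial solutions alike.

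\begin{Cor}\label{cor:BL}
Let $N\ge3$ and $K=1$. Suppose that $g$ is odd, $g(s)=o(|s|^{2^*-1})$ as $|s|\to\infty$, and $g(s)=\ell s+O(|s|\omega_0(|s|))$ as $s\to0$, where $\ell\ne0$ and $\omega_0$ is a Dini function. Then \eqref{eq} has a nontrivial solution in $H^1(\R^N)$ if and only if $\ell<0$ and $G(\zeta)>0$ for some $\zeta$.
\end{Cor}

The second concerns the equation
\begin{equation}\label{eq:Soave}
-\Delta u+\lambda u=\mu|u|^{p-2}u+|u|^{2^*-2}u\quad\text{in }\R^N,\qquad N\ge3,\quad2<p<2^*,\quad\mu<0.
\end{equation}
In his study of normalized solutions, Soave \cite[Theorem 1.2]{Soave} showed that any nontrivial $H^1$-solution to \eqref{eq:Soave} must be embedded. He excluded positive solutions for $N=3,4$, and for $N\ge5$ under an extra integrability assumption. Sign-changing and complex solutions were left undecided there.

\begin{Cor}\label{cor:Soave}
For every $\lambda\in\R$, the only solution to \eqref{eq:Soave} in $H^1(\R^N,\C)$ is $u=0$.
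\end{Cor}

The third shows that no solution to a nonlinear Helmholtz equation has better integrability than the radial ones.

\begin{Cor}\label{cor:Lq}
Let $K=1$ and $1\le q<\infty$. Suppose that $g$ is odd, of class $\cC^{1,\sigma}$ near $0$ for some $\sigma\in(0,1)$, and $g'(0)>0$. Then \eqref{eq} has a nontrivial bounded solution in $L^q(\R^N)$ if and only if $q>\frac{2N}{N-1}$.
\end{Cor}

When the mass of each component is prescribed separately, one arrives at the system
\begin{equation}\label{eq:system}
-\Delta u_i+\lambda_iu_i=\partial_iF(u)\quad\text{in }\R^N,\qquad u_i\in H^1(\R^N),\quad i=1,\ldots,K.
\end{equation}
An example is $F(s)=|s|^p/p$, the equation for orthonormal functions studied in \cite{GLN}. For nonnegative solutions and $N\le4$, the sign of the multipliers is usually found from the Liouville-type lemma of Ikoma \cite{Ikoma}. In general the $\lambda_i$ may have different signs, and then (G1) fails. The delicate case is that of a vanishing multiplier. The corresponding component may decay slowly, and it acts as a potential on the others. Put
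\[
Z:=\{s\in\R^K: s_i=0\text{ whenever }\lambda_i\ne0\}.
\]

\begin{Th}\label{th:system}
Let $2<p<2^*$ and let $F\in\cC^1(\R^K)$ be positively homogeneous of degree $p$. Suppose that $F>0$ on $Z\setminus\{0\}$ or $F<0$ on $Z\setminus\{0\}$. If $u$ solves \eqref{eq:system}, then
\begin{equation}\label{eq:potential}
|u|^{p-2}\in L^q(\R^N)\quad\text{for every }q>N/2.
\end{equation}
If moreover $u_i\ne0$ and $|\partial_iF(s)|\le C|s|^{p-2}|s_i|$ for all $s\in\R^K$, then $\lambda_i\ge0$.
\end{Th}

The sign condition is void if all $\lambda_i\ne0$. It holds for every $\lambda\in\R^K$ if $F$ is focusing, i.e.\ positive away from the origin.

\begin{Rem}
For powers in the range \eqref{eq:KTrange}, Corollary \ref{cor:Soave} and the last assertion of Theorem \ref{th:system} also follow directly from \cite{KochTataru}. What we add in these two statements is the remaining range of exponents. We do not know whether the Dini condition in (G2) can be replaced by $\omega(0^+)=0$, whether the $L^q$-assumption in Theorem \ref{th:Rellich}(ii) is needed, or whether the sign condition in Theorem \ref{th:system} can be removed.
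\end{Rem}

The proof of Theorem \ref{th:Rellich} follows the scheme of Kato \cite{Kato}, who compares a surface energy of $r^{(N-1)/2}u$ with that of $r^\beta u$ for large $\beta$. We put $G(u)$ itself into these energies, as in the monotonicity formula of Pacard \cite{Pacard}. A related family with a free exponent was used by Soave and Weth \cite{SoaveWeth} to prove unique continuation for sublinear equations. In this way the nonlinearity produces an error of size $\beta\omega(|u|)$ instead of $|x||W|$. The price is that $\beta$ cannot be chosen freely: it is limited by the size of $u$. The main new step is Lemma \ref{lem:positive}, where decay of $u$ allows a larger $\beta$, a larger $\beta$ gives more decay, and the Dini condition makes this process terminate at a finite radius.

In Theorem \ref{th:system} we use a virial identity with truncated weights. This device is familiar from the work of Froese and Herbst \cite{FroeseHerbst} on linear operators and of Pyke and Sigal \cite{PykeSigal} on periodic solutions to nonlinear wave equations. The point here is that subcriticality leaves enough room for the components with $\lambda_i=0$.

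Section \ref{sec:Rellich} is devoted to Theorem \ref{th:Rellich}. In Section \ref{sec:H1} we deduce Theorem \ref{th:H1} and the three corollaries, and Section \ref{sec:system} contains the proof of Theorem \ref{th:system}. A classical unique continuation result, which we need for vector-valued functions, is proved in Appendix \ref{app} for completeness.

\medskip

\noindent\textbf{Notation.} $S$ is the unit sphere in $\R^N$, with gradient $\nabla_\theta$ and Laplace--Beltrami operator $\Delta_\theta$. The norm and the inner product of $L^2(S)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, also for vector-valued functions. We write $\jx:=(1+|x|^2)^{1/2}$, $2^*:=\frac{2N}{N-2}$ if $N\ge3$, and $2^*:=\infty$ if $N=2$. The letters $c,C$ denote positive constants which may change from line to line.

\section{Proof of Theorem \ref{th:Rellich}}\label{sec:Rellich}

In this section $u$ satisfies the assumptions of Theorem \ref{th:Rellich} and does not vanish identically outside any ball. Since $g(u)$ is continuous, $u$ is of class $\cC^1\cap W^{2,2}_{loc}$. Since $u$ and $\Delta u$ are bounded near infinity, so is $\nabla u$. Increasing $\rho$ changes $\int_{A_R}G(u)\,dx$ only by a constant, so we may assume that $\rho\ge1$ and
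\begin{equation}\label{eq:bounds}
|u|\le\delta,\quad|\nabla u|\le L\quad\text{in }\Om_\rho.
\end{equation}
For $t>\log\rho$ and $\theta\in S$ put
\[
U(t,\theta):=u(e^t\theta),\qquad M(t):=\sup_{|x|\ge e^t}|u(x)|.
\]
The function $M$ is positive and nonincreasing, and $M(t)\to0$ as $t\to\infty$. Given $\beta>0$, let $v:=e^{\beta t}U$ and
\[
E_\beta(t):=\|v_t\|^2-\|\nabla_\theta v\|^2+\beta(\beta-N+2)\|v\|^2+2e^{(2\beta+2)t}\int_SG(U)\,d\theta.
\]
This function is locally absolutely continuous. We call a pair $(\beta,t)$ \emph{admissible} if
\[
\beta\ge N\quad\text{and}\quad\beta\,\omega(M(t))\le1.
\]
If $(\beta,t)$ is admissible, then so is $(\beta,\tau)$ for every $\tau\ge t$.

\begin{Lem}\label{lem:mono}
If $(\beta,t_0)$ is admissible, then
\[
E_\beta'(t)\ge2c_0e^{(2\beta+2)t}\|U(t)\|^2\quad\text{for a.e. }t\ge t_0.
\]
\end{Lem}

\begin{proof}
Equation \eqref{eq} reads $U_{tt}+(N-2)U_t+\Delta_\theta U+e^{2t}g(U)=0$, that is,
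\begin{equation}\label{eq:v}
v_{tt}+\Delta_\theta v+\beta(\beta-N+2)v+e^{(\beta+2)t}g(U)=(2\beta-N+2)v_t.
\end{equation}
Since $U_t=e^{-\beta t}v_t-\beta U$, we have
\[
\partial_t\big(e^{(2\beta+2)t}G(U)\big)=e^{(\beta+2)t}g(U)\cdot v_t+e^{(2\beta+2)t}\big((2\beta+2)G(U)-\beta\,U\cdot g(U)\big).
\]
Multiplying \eqref{eq:v} by $2v_t$ and integrating over $S$, we therefore get
\[
E_\beta'(t)=2(2\beta-N+2)\|v_t\|^2+2e^{(2\beta+2)t}\int_S\Big(2G(U)-\beta\big(U\cdot g(U)-2G(U)\big)\Big)\,d\theta.
\]
For $t\ge t_0$, condition (G2) gives $\beta(U\cdot g(U)-2G(U))\le\beta\,\omega(M(t_0))G(U)\le G(U)$. It remains to apply (G1).
\end{proof}

In the linear theory one makes $E_\beta(t_0)$ positive by letting $\beta\to\infty$ with $t_0$ fixed. This would destroy admissibility, so we argue differently.

\begin{Lem}\label{lem:positive}
There exists $\beta\ge N$ such that $E_\beta(t)>0$ for all sufficiently large $t$.
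\end{Lem}

\begin{proof}
By Lemma \ref{lem:mono} it suffices to find one admissible pair $(\beta,t)$ with $E_\beta(t)>0$. Suppose that there is none.

Choose $t_*$ with $N\omega(M(t_*))\le1$. Let $t\ge t_*$ and $\beta:=1/\omega(M(t))$. Then $(\beta,\tau)$ is admissible for all $\tau\ge t$, so $E_\beta(\tau)\le0$. The only negative term of $E_\beta$ is the second one. Hence Lemma \ref{lem:mono} and \eqref{eq:bounds} give
\[
2c_0\int_t^\infty e^{(2\beta+2)\tau}\|U(\tau)\|^2\,d\tau\le-E_\beta(t)\le e^{2\beta t}\|\nabla_\theta U(t)\|^2\le|S|L^2e^{(2\beta+2)t}.
\]
As $2\beta+2-N\ge\beta$, it follows that for every $h>0$
\[
\int_{|x|>e^{t+h}}|u|^2\,dx=\int_{t+h}^\infty e^{N\tau}\|U(\tau)\|^2\,d\tau\le Ce^{Nt-(2\beta+2-N)h}\le Ce^{Nt-\beta h},
\]
where $C=|S|L^2/(2c_0)$. Let $|x_0|\ge e^{t+h}$. The half-ball
\[
\big\{x:\ |x-x_0|<|u(x_0)|/(2L),\ (x-x_0)\cdot x_0>0\big\}
\]
is contained in $\{|x|>e^{t+h}\}$, and $|u|\ge|u(x_0)|/2$ there. Consequently,
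\begin{equation}\label{eq:step}
M(t+h)^{N+2}\le C_1\exp\Big(Nt-\frac h{\omega(M(t))}\Big)\quad\text{for all }t\ge t_*,\ h>0,
\end{equation}
with $C_1$ independent of $t$ and $h$.

We use \eqref{eq:step} twice. First we fix $t\ge t_*$ with $1/\omega(M(t))\ge2(N+2)$. Then $M(t+h)=O(e^{-2h})$ as $h\to\infty$, so $M(\tau)\le e^{-\tau}$ for all large $\tau$.

Next we take a large $t_0\ge\max\{t_*,1,\log C_1\}$ with $M(t_0)\le e^{-t_0}$, and define for $j\ge0$
\[
a_j:=2^jt_0,\qquad h_j:=(3N+5)\,a_j\,\omega(e^{-a_j}),\qquad t_{j+1}:=t_j+h_j.
\]
Because $\omega$ is nondecreasing,
\[
\sum_{j=0}^\infty a_j\,\omega(e^{-a_j})\le2\sum_{j=0}^\infty\int_{a_j/2}^{a_j}\omega(e^{-\sigma})\,d\sigma=2\int_0^{e^{-t_0/2}}\frac{\omega(\tau)}\tau\,d\tau.
\]
By the Dini condition we may choose $t_0$ so large that $\sum_jh_j\le1$. Then $t_j\le t_0+1$ and $t_j\le a_j$ for all $j$. We claim that $M(t_j)\le e^{-a_j}$. This holds for $j=0$. If it holds for some $j$, then $\omega(M(t_j))\le\omega(e^{-a_j})$, and \eqref{eq:step} yields
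\[
M(t_{j+1})^{N+2}\le C_1e^{Na_j-(3N+5)a_j}\le e^{-(2N+4)a_j}=e^{-(N+2)a_{j+1}}.
\]
This proves the claim. Letting $j\to\infty$ we obtain $M(t_0+1)=0$, which is impossible since $M$ is positive.
\end{proof}

We now pass from the exponent $\beta$ of Lemma \ref{lem:positive} to $b:=\frac{N-1}2$. Put
\[
m:=\beta-b>0,\qquad a:=m^2+\beta(\beta-N+2)>0,\qquad w(r,\theta):=r^bu(r\theta),
\]
and for $r>\rho$ let
\begin{gather*}
X(r):=\|w_r\|^2+\frac a{r^2}\|w\|^2+2r^{N-1}\int_SG(u(r\theta))\,d\theta,\qquad Y(r):=\frac1{r^2}\|\nabla_\theta w\|^2,\\
\Psi(r):=X(r)-Y(r).
\end{gather*}
For radial solutions, essentially the same function $\Psi$ appears in \cite{EvequozWeth,MMP}. By (G1),
\begin{equation}\label{eq:Xw}
X(r)\ge\|w_r\|^2+2c_0\|w\|^2.
\end{equation}

\begin{Lem}\label{lem:X}
For every $\eps\in(0,1)$ there is $c_\eps>0$ such that $X(r)\ge c_\eps r^{-\eps}$ for large $r$. If $|u|\in L^q(\Om_{2\rho})$ for some $q\in[1,\infty)$, then $\liminf_{r\to\infty}X(r)>0$.
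\end{Lem}

\begin{proof}
If $\frac d{dr}\|w\|^2>0$ for all large $r$, both assertions follow from \eqref{eq:Xw}. So we may assume that $\frac d{dr}\|w\|^2\le0$ along a sequence $r_n\to\infty$. With $r=e^t$ we have $v=r^mw$ and $v_t=r^m(rw_r+mw)$, whence
\[
r^{-2m-2}E_\beta(\log r)=\Psi(r)+\frac mr\,\frac d{dr}\|w\|^2.
\]
Thus Lemma \ref{lem:positive} gives
\begin{equation}\label{eq:rn}
\Psi(r_n)>0\quad\text{for large }n.
\end{equation}

The function $w$ satisfies $w_{rr}+r^{-2}\Delta_\theta w+r^bg(u)=b(b-1)r^{-2}w$. Differentiating as in the proof of Lemma \ref{lem:mono}, we find
\begin{align*}
\Psi'(r)={}&\frac2rY(r)+\frac{2(a+b(b-1))}{r^2}\langle w,w_r\rangle-\frac{2a}{r^3}\|w\|^2\\
&-(N-1)r^{N-2}\int_S\big(u\cdot g(u)-2G(u)\big)\,d\theta.
\end{align*}
By \eqref{eq:Xw} and (G2),
\begin{equation}\label{eq:Psi}
\Psi'(r)\ge\frac2rY(r)-\frac C{r^2}X(r)-(N-1)r^{N-2}\int_S\omega(|u|)G(u)\,d\theta.
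\end{equation}
The last term is at most $b\,\omega(M(\log r))X(r)/r$ in absolute value, and $\omega(M(\log r))\to0$. Hence for large $r$
\[
\Psi'\ge\frac2rY-\frac\eps rX\ge-\frac\eps r\Psi.
\]
So $r^\eps\Psi(r)$ is eventually nondecreasing, and \eqref{eq:rn} implies
\begin{equation}\label{eq:rough}
X(r)\ge\Psi(r)\ge c_\eps r^{-\eps}\quad\text{for large }r.
\end{equation}

Suppose now that $|u|\in L^q(\Om_{2\rho})$. We split the integral in \eqref{eq:Psi} according to whether $|u|\le r^{-1/(2q)}$ or not. On the first set $\omega(|u|)\le\omega(r^{-1/(2q)})$. On the second set $\omega(|u|)G(u)\le C\le Cr^{1/2}|u|^q$. Putting
\[
\kappa(r):=\frac Cr+b\,\omega(r^{-1/(2q)}),\qquad k(r):=Cr^{N-3/2}\int_S|u(r\theta)|^q\,d\theta,
\]
we obtain for large $r$
\[
\Psi'\ge\frac2rY-\frac\kappa rX-k\ge-\frac\kappa r\Psi-k.
\]
The function $\kappa(r)/r$ is integrable at infinity by the Dini condition, and $\int_R^\infty k\,dr\le CR^{-1/2}$. For large $R$ the factor $\gamma(r):=\exp\big(\int_R^r\kappa(\tau)\tau^{-1}d\tau\big)$ lies in $[1,2]$ for all $r\ge R$, and $(\gamma\Psi)'\ge-2k$. Using \eqref{eq:rough} with $\eps=1/4$, we get
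\[
\gamma(r)\Psi(r)\ge c_{1/4}R^{-1/4}-CR^{-1/2}\quad\text{for }r\ge R.
\]
We fix $R$ so large that the right-hand side is positive. Then $\Psi$, and hence $X$, is bounded away from $0$ on $[R,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Rellich}]
By (G1) and the definition of $X$,
\begin{equation}\label{eq:Xupper}
X(r)\le Cr^{N-1}\int_S\big(|\nabla u|^2+G(u)\big)(r\theta)\,d\theta.
\end{equation}
Let $\eta\in\cC_0^\infty(A_R)$ satisfy $0\le\eta\le1$, $|\nabla\eta|\le2$, and $\eta=1$ for $2\rho+1\le|x|\le R-1$. Testing \eqref{eq} with $\eta^2u$ and using (G1) and (G2), we get
\[
\int\eta^2|\nabla u|^2\,dx\le2\int\eta^2u\cdot g(u)\,dx+4\int|\nabla\eta|^2|u|^2\,dx\le C\int_{A_R}G(u)\,dx.
\]
Together with \eqref{eq:Xupper} this shows that
\[
\int_{2\rho+1}^{R-1}X(r)\,dr\le C\int_{A_R}G(u)\,dx,
\]
with $C$ independent of $R$. Since $\eps$ in Lemma \ref{lem:X} is arbitrary, both (i) and (ii) follow.
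\end{proof}

\section{Proof of Theorem \ref{th:H1} and of the corollaries}\label{sec:H1}

We first record a standard regularity property, which will be used in Section \ref{sec:system} as well.

\begin{Lem}\label{lem:reg}
If $g$ satisfies \eqref{eq:growth} and $u\in H^1(\R^N)^K$ solves \eqref{eq}, then $u\in W^{2,q}(\R^N)^K$ for all $2\le q<\infty$. In particular, $u$ is of class $\cC^1$ and tends to $0$ at infinity.
\end{Lem}

\begin{proof}
We have $|u|\in L^q(\R^N)$ for $2\le q<\infty$. If $N=2$, this is the Sobolev embedding. If $N\ge3$, Kato's inequality gives $-\Delta|u|\le C(1+|u|^{2^*-2})|u|$ with $|u|^{2^*-2}\in L^{N/2}(\R^N)$, and the iteration of Brezis and Kato \cite{BrezisKato} applies. By \eqref{eq:growth}, $-\Delta u+u\in L^q(\R^N)^K$ for the same $q$, and the $L^q$-estimates complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:H1}]
Let $u\in H^1(\R^N)^K$ be a solution. By Lemma \ref{lem:reg} it is bounded and tends to $0$ at infinity. So \eqref{eq:growth} gives $|g(u)|\le C|u|$ and $|G(u)|\le C|u|^2$. In particular $G(u)\in L^1(\R^N)$, which is incompatible with Theorem \ref{th:Rellich}(i). Therefore $u$ has compact support. Since $|\Delta u|\le C|u|$, Lemma \ref{lem:UC} shows that $u=0$.
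\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BL}]
If $\ell<0$ and $G(\zeta)>0$, then the assumptions of \cite[Theorem 1]{BerLions} are satisfied, and that theorem provides a positive solution in $H^1(\R^N)$. Conversely, let $u\in H^1(\R^N)$ be a nontrivial solution. Proposition \ref{prop:G} and Theorem \ref{th:H1} exclude $\ell>0$. The Poho\v zaev identity \cite[Proposition 1]{BerLions}
\begin{equation}\label{eq:Poh}
\frac1{2^*}\int_{\R^N}|\nabla u|^2\,dx=\int_{\R^N}G(u)\,dx
\end{equation}
shows that $G$ is positive somewhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Soave}]
We identify $\C$ with $\R^2$. Then \eqref{eq:Soave} has the form \eqref{eq} with
\[
G(s)=-\frac\lambda2|s|^2+\frac\mu p|s|^p+\frac1{2^*}|s|^{2^*},
\]
and \eqref{eq:growth} holds. Let $u\ne0$ be a solution. Combining \eqref{eq:Poh} with $\int|\nabla u|^2\,dx=\int u\cdot g(u)\,dx$, we get, as in \cite{Soave},
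\[
\lambda\Big(\frac12-\frac1{2^*}\Big)\int_{\R^N}|u|^2\,dx=\mu\Big(\frac1p-\frac1{2^*}\Big)\int_{\R^N}|u|^p\,dx<0.
\]
Thus $\lambda<0$. Since $g(s)=-\lambda s+O(|s|^{p-1})$ as $s\to0$, Proposition \ref{prop:G} and Theorem \ref{th:H1} give $u=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lq}]
Let $q_0:=\frac{2N}{N-1}$, and let $u\in L^q(\R^N)$ be a bounded solution with $q\le q_0$. Then $u\in L^{q_0}(\R^N)$. Moreover $\nabla u$ is bounded, so $u$ tends to $0$ at infinity. By the H\"older inequality,
\[
\int_{R_0<|x|<R}|u|^2\,dx\le CR\Big(\int_{|x|>R_0}|u|^{q_0}\,dx\Big)^{2/q_0}
\]
for all $R>R_0$. As $R_0$ is arbitrary and $|G(u)|\le C|u|^2$, we obtain $\int_{A_R}G(u)\,dx=o(R)$. Proposition \ref{prop:G} and Theorem \ref{th:Rellich}(ii) imply that $u$ has compact support, and $u=0$ by Lemma \ref{lem:UC}.

For the converse we use \cite[Theorem 1.2]{MMP}. It states that if $g\in\cC^{1,\sigma}(\R)$ is odd and positive on $(0,\infty)$, and $g'(0)>0$, then for each $\alpha>0$ there is a radial solution with $u(0)=\sup|u|=\alpha$ and $u(x)=O(|x|^{(1-N)/2})$. Modifying our $g$ away from the origin and taking $\alpha$ small, we get a nontrivial bounded solution which belongs to $L^q(\R^N)$ for all $q>q_0$.
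\end{proof}

\section{Proof of Theorem \ref{th:system}}\label{sec:system}

Let $u$ be a solution to \eqref{eq:system}. By homogeneity $|\nabla F(s)|\le C|s|^{p-1}$, so Lemma \ref{lem:reg} applies. After reordering the components we write $u=(v,w)$, where $v$ consists of the components with $\lambda_i\ne0$ and $w$ of those with $\lambda_i=0$. Either group may be empty.

\begin{Lem}\label{lem:weight}
If $m>0$ and $N+m<\frac{2p}{p-2}$, then
\[
\int_{\R^N}\jx^m\big(|\nabla u|^2+|v|^2+|u|^p\big)\,dx<\infty.
\]
\end{Lem}

Such $m$ exist precisely because $p<2^*$.

\begin{proof}
For $\nu\in(0,1)$ put
\[
\vp(x):=\Big(\frac{1+|x|^2}{1+\nu|x|^2}\Big)^{m/2},\qquad
\chi:=\operatorname{div}(\vp x)=\Big(N+\frac{m|x|^2}{1+|x|^2}-\frac{m\nu|x|^2}{1+\nu|x|^2}\Big)\vp.
\]
The function $\vp$ is bounded and radially nondecreasing, and $\vp\le\jx^m$. Since $\nu/(1+\nu|x|^2)\le\jx^{-2}$, a direct computation gives
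\begin{equation}\label{eq:chi}
N\vp\le\chi\le(N+m)\vp,\qquad|\Delta\chi|\le C\jx^{-2}\vp.
\end{equation}
Here and below, all constants, including those in $O(\cdot)$, are independent of $\nu$, and all integrals are over $\R^N$. Define
\[
I:=\int\vp\big(|\nabla u|^2+|v|^2+|u|^p\big)\,dx,\qquad\cR:=\int\vp\big(|v||u|^{p-1}+\jx^{-2}|u|^2\big)\,dx.
\]
Both are finite. We first show that $I\le C\cR$.

Testing the $i$-th equation with $\chi u_i$, we obtain
\[
\int\chi\big(|\nabla u_i|^2+\lambda_iu_i^2-u_i\partial_iF(u)\big)\,dx=\frac12\int u_i^2\Delta\chi\,dx=O(\cR).
\]
If $\lambda_i\ne0$, then $|u_i\partial_iF(u)|\le C|v||u|^{p-1}$, and so
\begin{equation}\label{eq:Nv}
\int\chi\big(|\nabla u_i|^2+\lambda_iu_i^2\big)\,dx=O(\cR)\quad\text{whenever }\lambda_i\ne0.
\end{equation}
Summing over the remaining indices and using $u\cdot\nabla F(u)=pF(u)$, we get
\begin{equation}\label{eq:Nw}
\int\chi|\nabla w|^2\,dx=p\int\chi F(u)\,dx+O(\cR).
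\end{equation}

Next let $\cL:=\frac12|\nabla u|^2+\frac12\sum_i\lambda_iu_i^2-F(u)$. By \eqref{eq:system}, the tensor $T_{jk}:=\partial_ju\cdot\partial_ku-\delta_{jk}\cL$ is divergence free. It is integrable and $\vp$ is bounded, so after a standard cut-off we may test it with the vector field $\vp x$. This gives
\[
\int\big(\vp|\nabla u|^2+(x\cdot\nabla\vp)|\partial_ru|^2\big)\,dx=\int\chi\cL\,dx.
\]
We drop the nonnegative second term on the left and evaluate the right-hand side by \eqref{eq:Nv} and \eqref{eq:Nw}. In view of \eqref{eq:chi},
\[
\int\vp|\nabla u|^2\,dx\le\Big(\frac12-\frac1p\Big)\int\chi|\nabla w|^2\,dx+C\cR\le\frac{(N+m)(p-2)}{2p}\int\vp|\nabla u|^2\,dx+C\cR.
\]
The last coefficient is less than $1$, hence $\int\vp|\nabla u|^2\,dx\le C\cR$. Returning to \eqref{eq:Nv} and \eqref{eq:Nw}, we see that
\[
\int\vp|v|^2\,dx\le C\cR\quad\text{and}\quad\Big|\int\chi F(u)\,dx\Big|\le C\cR.
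\]
By assumption, $\pm F(0,w)\ge c|w|^p$ for a fixed choice of the sign. Both $|F(u)-F(0,w)|$ and $|u|^p-|w|^p$ are bounded by $C|v||u|^{p-1}$. Therefore
\[
c|u|^p\le\pm F(u)+C|v||u|^{p-1}.
\]
Multiplying by $\chi$ and integrating, we get $\int\vp|u|^p\,dx\le C\cR$. Thus $I\le C\cR$.

It remains to absorb $\cR$. Let $\eps>0$. We have
\[
|v||u|^{p-1}\le|u|^{(p-2)/2}\big(|v|^2+|u|^p\big),\qquad\jx^{-2}|u|^2\le\eps|u|^p+C_\eps\jx^{-2p/(p-2)}.
\]
By Lemma \ref{lem:reg}, $|u|^{(p-2)/2}\le\eps$ outside some ball, and on that ball $\vp$ is bounded independently of $\nu$. The function $\jx^{m-2p/(p-2)}$ is integrable by the choice of $m$. Hence $\cR\le2\eps I+C_\eps$. Taking $\eps$ small, we conclude that $I$ is bounded independently of $\nu$. The lemma follows by letting $\nu\to0$ and using monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:system}]
Since $u$ is bounded, it suffices to prove \eqref{eq:potential} for $\frac N2<q<\frac p{p-2}$. Let $\kappa:=(p-2)q/p\in(0,1)$. Then $\kappa\cdot\frac{2p}{p-2}=2q>N$, so we can choose $m$ as in Lemma \ref{lem:weight} with $\kappa(N+m)>N$. This means that $m\kappa/(1-\kappa)>N$, and the H\"older inequality gives
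\[
\int_{\R^N}|u|^{(p-2)q}\,dx\le\Big(\int_{\R^N}\jx^m|u|^p\,dx\Big)^\kappa\Big(\int_{\R^N}\jx^{-\frac{m\kappa}{1-\kappa}}\,dx\Big)^{1-\kappa}<\infty.
\]

For the last assertion, set $W:=\partial_iF(u)/u_i$ where $u_i\ne0$, and $W:=0$ elsewhere. Then $|W|\le C|u|^{p-2}$, so $W\in L^{(N+1)/2}(\R^N)\cap L^\infty(\R^N)$ by \eqref{eq:potential}. Moreover, $u_i\in H^2(\R^N)\setminus\{0\}$ and
\[
(-\Delta-W)u_i=-\lambda_iu_i.
\]
According to Koch and Tataru \cite{KochTataru}, if $N\ge2$ and $W\in L^{(N+1)/2}(\R^N)$, then $-\Delta-W$ has no positive eigenvalue. Hence $\lambda_i\ge0$.
\end{proof}

\appendix

\section{A unique continuation lemma}\label{app}

\begin{Lem}\label{lem:UC}
Let $u:\R^N\to\R^K$ be of class $\cC^1\cap W^{2,2}_{loc}$ and have compact support. If $|\Delta u|\le\Lambda|u|$ a.e.\ for some constant $\Lambda$, then $u=0$.
\end{Lem}

\begin{proof}
Let $u=0$ for $|x|\ge e^T$. Put $U(t,\theta):=u(e^t\theta)$ and $v:=e^{\beta t}U$. As in \eqref{eq:v},
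\[
v_{tt}+\Delta_\theta v+\big(\beta(\beta-N+2)+e^{2t}\big)v=(2\beta-N+2)v_t+h,
\]
where $|h|\le(\Lambda+1)e^{2t}|v|$. So the function
\[
E(t):=\|v_t\|^2-\|\nabla_\theta v\|^2+\big(\beta(\beta-N+2)+e^{2t}\big)\|v\|^2
\]
satisfies, for a.e.\ $t\le T$,
\[
E'=2(2\beta-N+2)\|v_t\|^2+2e^{2t}\|v\|^2+2\langle h,v_t\rangle\ge\big(2(2\beta-N+2)-(\Lambda+1)^2e^{2T}\big)\|v_t\|^2.
\]
For all large $\beta$ it follows that $E$ is nondecreasing on $(-\infty,T]$. Since $E(T)=0$, we have $E\le0$ there, and thus
\[
\beta(\beta-N+2)\|U(t)\|^2\le\|\nabla_\theta U(t)\|^2\quad\text{for }t\le T.
\]
Letting $\beta\to\infty$ gives $U=0$.
\end{proof}

\end{document}
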